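\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}

\def\w{\wedge}
\def\dbar{\bar\partial}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Ok{{\mathcal O}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\Pk{{\mathcal P}}
\def\T{{\mathcal T}}
\def\A{{\mathcal A}}
\def\Rk{{\mathcal R}}
\def\Nk{{\mathcal N}}
\def\dist{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[$C^1$ solutions of the $\dbar$-equation]
{$C^1$ solutions of the $\dbar$-equation on an analytic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a reduced Stein space and let $\phi$ be a smooth $\dbar$-closed
$(0,q)$-form on $X$, $q\ge1$. We prove that $\dbar\psi=\phi$ has a solution
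that is smooth on $X_{reg}$ and of class $C^1$ across $X_{sing}$. Earlier
general results allow polynomial growth at $X_{sing}$. Semi-globally our
solution comes from a Koppelman formula and is of class $C^{1,\alpha}$ for
some $\alpha>0$. The result is sharp: in no dimension and no degree can
$\alpha$ be chosen independently of $X$. The existence theorems extend to
$(p,q)$-forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a reduced analytic space, countable at infinity but not
necessarily of pure dimension. A form on $X_{reg}$ is {\it smooth on $X$} if
near each point of $X$ it is the pull-back, under a local embedding in some
$\C^n$, of a smooth ambient form. We write $\E_{0,q}(X)$ for the space of
such $(0,q)$-forms. Forms of class $C^1$ or $C^{1,\alpha}$ on $X$ are
defined likewise. In particular they are bounded near $X_{sing}$. Equations
between forms on $X$ are understood on $X_{reg}$.

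Henkin and Polyakov, \cite{HP}, solved $\dbar\psi=\phi$ on the regular part
of a reduced complete intersection when $\phi$ is smooth and $\dbar$-closed.
Andersson and Samuelsson, \cite{AS0}, see also \cite{AS1} and \cite{AS2},
did so on every Stein space of pure dimension. Their Koppelman formulas give
solutions that are smooth on $X_{reg}$ and $O(\delta^{-M})$ for some $M$,
where $\delta$ is the distance to $X_{sing}$. They also point out that a
solution that is smooth on $X$ need not exist. In this paper we determine
how much regularity can be had in general. Our first result is semi-global.

\begin{thm}\label{main}
Let $Z$ be a reduced subvariety of a pseudoconvex open set
$\Omega\subset\C^n$, and let $\omega\Subset\Omega$ be open. There are a
number $\alpha>0$ and linear operators
$$
\K\colon\E_{0,q+1}(Z)\to
C^{1,\alpha}_{0,q}(Z\cap\omega)\cap\E_{0,q}(Z_{reg}\cap\omega),
\qquad \Pk\colon\E_{0,0}(Z)\to\Ok(\omega),
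$$
such that on $Z_{reg}\cap\omega$
\begin{align}
\phi&=\dbar\K\phi+\K\dbar\phi, &&\phi\in\E_{0,q}(Z),\ q>0,\label{kop1}\\
\phi&=\K\dbar\phi+\Pk\phi, &&\phi\in\E_{0,0}(Z).\label{kop2}
\end{align}
Moreover, there are constants $C,N$ and a compact set $L\subset\Omega$ such
that $\K\phi$ is the pull-back of a form $\Psi$ in $\omega$ with
\begin{equation}\label{est}
\|\Psi\|_{C^{1,\alpha}(\omega)}\le C\|\Phi\|_{C^N(L)}
\end{equation}
for every smooth extension $\Phi$ of $\phi$ to $\Omega$.
\end{thm}

Thus in \cite[Theorem~1.1]{AS0} one can take $M=0$, and the solution is
even differentiable in the ambient space. Taking $\dbar\Psi$ we get

\begin{cor}
Each smooth $\dbar$-closed $(0,q)$-form on $Z$, $q\ge 1$, agrees on
$Z_{reg}\cap\omega$ with the pull-back of a $\dbar$-closed form of class
$C^\alpha$ in $\omega$.
\end{cor}

The local solutions can be patched together.

\begin{thm}\label{global}
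Let $X$ be a reduced analytic space, let $q\ge1$, and assume that
$H^q(X,\Ok_X)=0$, for instance that $X$ is Stein. If $\phi\in\E_{0,q}(X)$
and $\dbar\phi=0$, then $\phi=\dbar\psi$ for a form $\psi$ that is smooth on
$X_{reg}$ and of class $C^1$ on $X$. Near each point of $X$, $\psi$ is of
class $C^{1,\alpha}$ for some $\alpha>0$.
\end{thm}

No smaller H\"older class than $C^1$ works for all spaces.

\begin{thm}\label{sharp}
Let $1\le q\le d$ and $0<\alpha\le1$. There are an algebraic hypersurface
$Z\subset\C^{d+1}$ through $0$ and a $\dbar$-closed $(0,q)$-form $\phi$ on
$Z$, with polynomial coefficients, such that $\dbar\psi=\phi$ has no
solution of class $C^{1,\alpha}$ in any neighborhood of $0$ in $Z$.
\end{thm}

The disjoint union of these examples for $\alpha=1,1/2,1/3,\ldots$ is a
Stein space on which the exponent in Theorem~\ref{global} must depend on the
point.

The formulas of \cite{AS2} were extended to $(p,q)$-forms by Samuelsson
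Kalm, \cite{SK}. Our results extend as well. Let $\widehat\Omega^p_X$ be the
sheaf of pull-backs to $X_{reg}$ of ambient holomorphic $p$-forms.

\begin{thm}\label{pq}
Theorems~\ref{main} and~\ref{global} hold for $(p,q)$-forms, with
$\Pk\phi$ a holomorphic $p$-form and with $\widehat\Omega^p_X$ in place of
$\Ok_X$.
\end{thm}

H\"older and $L^p$ estimates, for rougher data than ours, are known for
special singularities. See \cite{FG} for curves, \cite{RZ} for weighted
homogeneous varieties, and \cite{ALRSW} for canonical surfaces. For
arbitrary singularities, Forn\ae ss, \O vrelid and Vassiliadou, \cite{FOV},
treat data that vanish to high order on $X_{sing}$. For general smooth data
of arbitrary degree we know of no earlier result that gives even a bounded
solution. On the other hand, our $\K$ is not given by a single intrinsic
kernel as in \cite{AS0}, and we have no explicit lower bound for $\alpha$.

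For the operator $d$, bounded primitives on singular sets were obtained from
Lipschitz retractions by Valette, \cite{V2}, and Shartser and Valette,
\cite{SV}. Such maps do not commute with $\dbar$. We therefore replace
$\phi$ by its holomorphic Taylor polynomial $F(w,z)$ at a variable point
$w$, as in the Spencer complex of jets. Up to a small error this turns
$\dbar$ into $d_w$, and we are free to move $w$ by a Lipschitz homotopy. The
homotopy we use pushes the $t^M$-neighborhood of $Z$ into $Z$ at time $t$.
This leaves room for a regularization, which yields H\"older continuity. The
errors at time $t$ are $O(t^k)$ with $k$ as large as we wish. They can
therefore be removed by the residue currents from \cite{AW} and \cite{AS2},
which only cost a fixed power of $1/t$.

The homotopy is constructed in Section~\ref{lipsec}. Forms in two variables
are introduced in Section~\ref{twosec}, and Koppelman formulas for them in
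Section~\ref{koppsec}. These are combined in Section~\ref{poinsec}, and
Theorems~\ref{main} and~\ref{global} follow in Section~\ref{pfs}.
Theorems~\ref{sharp} and~\ref{pq} are proved in the last two sections.

\section{A Lipschitz deformation associated to a subanalytic set}
\label{lipsec}

In this section {\it definable} means globally subanalytic, and $f\sim g$
means that $f/C\le g\le Cf$ for a constant $C$. We refer to \cite{BM} for
subanalytic sets and \L ojasiewicz' inequality. We need two results of
Valette, \cite{V1}; see also \cite[Theorem~2.1.2, Lemma~2.1.5 and
Proposition~2.2.1]{V2}.

\smallskip
\noindent(V1) {\it If $S\subset\R^m$ is definable and has empty interior,
then some definable bi-Lipschitz homeomorphism of $\R^m$ maps $S$ into a
finite union of graphs of definable Lipschitz functions on $\R^{m-1}$.}

\smallskip
\noindent(V2) {\it If $\xi\ge0$ is a definable function on $\R^m$, then on
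each element of some finite definable partition of $\R^m$, $\xi$ is $\sim$ a
product of rational powers of distances to definable sets.}

\begin{prop}\label{deform}
Let $\xi_1,\ldots,\xi_l\ge0$ be continuous definable functions on $\R^m$ and
let $K\subset\R^m$ be compact. There are $t_0>0$, integers $C,M\ge1$, and a
Lipschitz map $h\colon[0,t_0]\times K\to\R^m$, $(t,p)\mapsto h_t(p)$, such
that $h_0(p)=p$ and, for all $j$,
\begin{align}
\xi_j(h_t(p))&\le C\xi_j(p),\label{decr}\\
\xi_j(h_t(p))&=0\quad\text{if}\quad\xi_j(p)\le t^M.\label{coll}
\end{align}
\end{prop}

Notice that $h_t$ is not required to fix the points of $\{\xi_j=0\}$. This
would be impossible already for a cusp. The inductive scheme and condition
\eqref{decr} are taken from the contraction of a germ to a point in
\cite[Theorem~2.3.1]{V2}. The new feature is \eqref{coll}. We begin with a
variant of \cite[Lemma~2.2.3]{V2}. Write $p=(x,y)\in\R^{m-1}\times\R$.

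\begin{lma}\label{prep}
After a definable bi-Lipschitz change of variables, there are a number $R$
with $K\subset\{|y|\le R\}$, definable Lipschitz functions
$\eta_0\le\cdots\le\eta_k$ on $\R^{m-1}$ with $\eta_0\le-R$ and
$\eta_k\ge R$, and finitely many definable open sets $D\subset\R^{m-1}$ with
dense union, such that the following holds.

Fix $\xi=\xi_j$, $D$ and $i$. Parametrize the segment between
$(x,\eta_{i-1}(x))$ and $(x,\eta_i(x))$ affinely by $\tau\in[0,1]$, and let
$A(x)$ and $B(x)$ be the values of $\xi$ at $\tau=0$ and $\tau=1$. For one
of the two orientations there is $\kappa\neq0$ such that, for
$x\in\overline D$ and $0<\tau\le1$,
\begin{equation}\label{types}
\xi\sim A+\tau^\kappa B\quad\text{if }\kappa>0,\qquad
\xi\sim\min(A,\tau^\kappa B)\quad\text{if }\kappa<0.
\end{equation}
\end{lma}

\begin{proof}
Apply (V2) to each $\xi_j$, and let $W_\nu$ be the sets whose distance
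functions occur. Apply (V1) to the union of the boundaries of the $W_\nu$
and of the elements of the partitions. We may then assume that these
boundaries lie in the graphs of definable Lipschitz functions $\theta_i$.
We add the constants $\pm R$ to this family and, taking maxima and minima,
arrange that $\theta_0\le\theta_1\le\cdots$.

Consider a connected component of $\{\theta_{i-1}(x)<y<\theta_i(x)\}$. It
meets none of the boundaries. Hence $\xi$ either vanishes there or is $\sim$
a product of powers of the functions $\dist(\cdot,\partial W_\nu)$. In the
lower half of the component let $u=y-\theta_{i-1}(x)$. As the graphs are
Lipschitz, the distance to their union is $\gtrsim u$. Therefore
$$
\dist((x,y),\partial W_\nu)\sim u+b_\nu(x),\qquad
b_\nu(x)=\dist\big((x,\theta_{i-1}(x)),\partial W_\nu\big).
$$
Add the Lipschitz functions $(\theta_{i-1}+\theta_i)/2$ and
$\theta_{i-1}+\min(b_\nu,(\theta_i-\theta_{i-1})/2)$ to the family, do the
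same for the upper halves, and reorder to get the $\eta_i$. Let the $D$ be
the open cells of a cell decomposition such that the difference of any two
functions in the enlarged family has constant sign on each cell.

Between $\eta_{i-1}$ and $\eta_i$ over $D$, each $u+b_\nu$ is now $\sim u$
or $\sim b_\nu$. Thus, with $\lambda=\eta_i-\eta_{i-1}$ and a suitable
orientation,
$$
\xi\sim a(x)\big(b(x)+\tau\lambda(x)\big)^\kappa,\qquad a,b\ge0.
$$
If $\kappa=0$ or $\lambda\equiv0$ on $D$, then $\xi\sim A\sim B$, and
\eqref{types} holds with $\kappa$ replaced by $1$. Otherwise we use that
$b+\tau\lambda\sim\max(b,\tau(b+\lambda))$, and that by continuity
$A\sim ab^\kappa$ and $B\sim a(b+\lambda)^\kappa$. (If $\kappa<0$, then
$b>0$ wherever $a>0$, since $\xi$ is locally bounded.) This gives
\eqref{types} for $x\in D$, and by continuity for $x\in\overline D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{deform}]
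We use induction on $m$, the case $m=0$ being trivial. The statement is
invariant under definable bi-Lipschitz maps. We may therefore assume that we
are in the situation of Lemma~\ref{prep} and that $K=K'\times[-R,R]$, where
$K'$ is a closed ball. Apply the induction hypothesis to $K'$ and all the
functions
$$
\lambda_i=\eta_i-\eta_{i-1},\qquad \xi_j(x,\eta_i(x)),\qquad\dist(x,D).
$$
We get a map $h'$ and an exponent $M'$. Write $x'=h'_t(x)$. By
\eqref{decr}, $x\in\overline D$ implies $x'\in\overline D$.

Let $s=t^L$, where $L$ is a large integer, and assume that $t_0\le1/4$. For
$\tau\in[0,1]$ let $\tau'$ be the point in $[0,1]$ closest to
$(\tau-s)/(1-2s)$. This rule fixes $0$ and $1$ and commutes with
$\tau\mapsto1-\tau$. Moreover $\tau'\le2\tau$, $\tau'=0$ if $\tau\le s$,
and $\tau'\ge\tau/2$ if $\tau\ge2s$. Define
$$
h_t\big(x,\eta_{i-1}(x)+\tau\lambda_i(x)\big)=
\big(x',\eta_{i-1}(x')+\tau'\lambda_i(x')\big).
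$$
This is well defined because $\lambda_i(x')\lesssim\lambda_i(x)$. For two
points $(x,y)$ and $(\tilde x,\tilde y)$ in the closed band between
$\eta_{i-1}$ and $\eta_i$, with parameters $\tau$ and $\tilde\tau$, we have
$$
|\tau-\tilde\tau|\lambda_i(x')\lesssim|\tau-\tilde\tau|\lambda_i(x)
\lesssim|x-\tilde x|+|y-\tilde y|.
$$
Since $\tau'$ is Lipschitz in $(t,\tau)$, it follows that $h$ is Lipschitz
in $(t,p)$ on each of the finitely many closed bands. Hence it is Lipschitz
on the convex set $[0,t_0]\times K$.

It remains to check \eqref{decr} and \eqref{coll}. Fix $\xi$, $D$ and $i$,
let $x\in\overline D$, and let $\xi'$, $A'$, $B'$ be the values at the image
point. We know that $A'\lesssim A$, and that $A'=0$ if $A\le t^{M'}$. The
same holds for $B$. This settles the case $\tau=0$, so let $\tau>0$. We
choose first $L$ large, then $M$ large, and finally $t_0$ small.

If $\kappa>0$, then $\xi'\sim A'+(\tau')^\kappa B'\lesssim\xi$. Assume that
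$\xi\le t^M$. Then $A\lesssim t^M$, so $A'=0$. Moreover, either $\tau\le s$
and $\tau'=0$, or else $B\lesssim t^{M-\kappa L}$ and $B'=0$. Hence
$\xi'=0$.

If $\kappa<0$, then $B\lesssim\xi\lesssim A$ and $\xi'\lesssim A'$. If
$B(x)=0$, then $\xi=0$ for $\tau>0$, and so $A(x)=0$ by continuity. By
\L ojasiewicz' inequality, $A^\nu\lesssim B$ on $\overline D\cap K'$ for
some $\nu$. Thus $\xi\le t^M$ implies $A\lesssim t^{M/\nu}$, whence $A'=0$
and $\xi'=0$. This proves \eqref{coll}. If $\tau\ge2s$, then
$\tau'\ge\tau/2$, and \eqref{decr} follows from \eqref{types}. If
$A\le t^{M'}$, then $\xi'=0$. In the remaining case
$$
\tau^\kappa B\gtrsim t^{\kappa L+\nu M'}\ge1\gtrsim A,
$$
provided that $L\ge\nu M'/|\kappa|$. Then
$\xi\sim A\gtrsim A'\gtrsim\xi'$.
\end{proof}

\section{Forms in two variables}\label{twosec}

Let $Z\subset\Omega$ be as in Theorem~\ref{main}. A {\it piece} of $Z$ is
an open subset $\sigma$ of $Z_{reg}$, subanalytic and relatively compact in
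$Z$, such that the germ of $\sigma$ at each $x\in\bar\sigma$ lies in one
irreducible component of the germ $(Z,x)$. A finite family $\Sigma$ of
pieces {\it covers} an open set $U\Subset\Omega$ if
$Z\cap U\subset\bigcup_{\sigma\in\Sigma}\bar\sigma$.

Such families exist. Take a subanalytic triangulation of $Z$ that is
compatible with $Z_{sing}$, \cite{Ha}. A maximal open simplex $\sigma$ is
open in $Z_{reg}$, and each point of $\bar\sigma$ has arbitrarily small
neighborhoods that meet $\sigma$ in a connected set. Hence $\sigma$ is a
piece.

Let $\T^q(U)$ be the space of finite sums
$$
F(w,z)=\sum_\beta F_\beta(w)z^\beta,\qquad w\in U,\ z\in\C^n,
$$
where the $F_\beta$ are $q$-forms in $dw,d\bar w$ with finite
$C^1(U)$-norm. Norms of $F$ are sums of the norms of the $F_\beta$. The
operator $d$ and all pull-backs act on $w$ only. The following two
definitions apply whenever the coefficients are continuous.

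Given $\Sigma$, we write $F\equiv_k0$ in $U$ if
$$
\big|F(w,z)|_{T_wZ}\big|\le C|z-w|^k,\qquad z,w\in\sigma\cap U,\quad
\sigma\in\Sigma,
$$
and we let $[F]_k$ be the best constant $C$. We also put
$\Delta F(z)=\sum_\beta F_\beta^{0,q}(z)z^\beta$. This is the
$(0,q)$-component of the restriction to the diagonal. Since $F$ is
holomorphic in $z$,
\begin{equation}\label{diag}
\dbar\Delta F=\Delta dF.
\end{equation}
If $\Sigma$ covers $U$ and $F\equiv_10$, then $\Delta F$ pulls back to zero
on $Z_{reg}\cap U$.

For a smooth ambient $(0,q)$-form $\Phi$, let $\Phi^{(\beta)}$ be the result
of applying the holomorphic derivative $\partial^\beta/\partial w^\beta$ to
its coefficients, and put
$$
J^m\Phi(w,z)=\sum_{|\beta|\le m}\Phi^{(\beta)}(w)(z-w)^\beta/\beta!.
$$
Then $\Delta J^m\Phi=\Phi$. The sum $\partial_wJ^m\Phi$ telescopes, and so
\begin{equation}\label{jet}
dJ^m\Phi=J^m\dbar\Phi+O(|z-w|^m).
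\end{equation}

The next lemma rests on treating $z$ and $\bar z$ as independent variables
in Taylor series. This device goes back to Malgrange, \cite{Ma}.

\begin{lma}\label{polar}
Let $\sigma$ be a piece, $W\subset\Omega$ a neighborhood of $\bar\sigma$,
and $m\ge1$. There are $C$ and $N$ such that
$$
\big|J^m\Phi(w,z)|_{T_wZ}\big|\le C\|\Phi\|_{C^N(W)}|z-w|^m,
\qquad z,w\in\sigma,
$$
for each smooth $(0,q)$-form $\Phi$ in $W$ that pulls back to zero on
$Z_{reg}\cap W$.
\end{lma}

\begin{proof}
Let $\pi\colon\tilde Z\to Z$ be a resolution of singularities of the Nash
modification of $Z$, biholomorphic over $Z_{reg}$. Locally on $\tilde Z$
there are then pointwise linearly independent holomorphic maps
$v_1,\ldots,v_d$ into $\C^n$ such that the $v_i(b)$ span $T_{\pi b}Z$
whenever $\pi b\in Z_{reg}$. Let $S$ be the closure of $\pi^{-1}\sigma$. It
is compact and subanalytic. Let $Y=\{(a,b)\in S\times S:\pi a=\pi b\}$. By
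\L ojasiewicz' inequality there is an integer $\nu\ge1$ such that
\begin{equation}\label{loj}
\dist((a,b),Y)^\nu\lesssim|\pi a-\pi b|,\qquad a,b\in S.
\end{equation}

Fix $(a_0,b_0)\in Y$ and let $x=\pi a_0$. We claim that if
$c\in\C[[z-x]]$, then the formal series $c\circ\pi$ vanishes at $a_0$ if and
only if it vanishes at $b_0$. Let $Z'$ be the component of $(Z,x)$ that
contains the germ of $\sigma$, and let $\mathfrak p\subset\C[[z-x]]$ be
generated by its ideal. The germs of $\tilde Z$ at $a_0$ and $b_0$ are
irreducible and meet $\pi^{-1}\sigma$, so $\pi$ maps both into $Z'$. It
suffices to see that at either point the kernel of $\pi^*$ is $\mathfrak p$.
The completion of an analytic local domain is a domain. Thus
$\C[[z-x]]/\mathfrak p$ is a domain, and it is finite over
$\C[[z_1,\ldots,z_d]]$ in suitable linear coordinates centered at $x$. A
larger kernel would therefore contain a nonzero series $c(z_1,\ldots,z_d)$.
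Take one of minimal order. The Jacobian of $(\pi_1,\ldots,\pi_d)$ is not
identically zero, so by the chain rule all $\partial c/\partial z_i$ are in
the kernel too. Hence $c$ is a nonzero constant, which is absurd. The claim
follows.

Let $\mu=\nu m$, let $\bar v_I=\bar v_{i_1}\w\ldots\w\bar v_{i_q}$, and
consider the smooth function
$$
f(a,b)=J^\mu\Phi(\pi b,\pi a)\big(\bar v_I(b)\big).
$$
Let $T(z,\bar z)$ be the Taylor series of $\Phi$ at $x$. The Taylor series
of $J^\mu\Phi(w,z)$ at $(x,x)$ agrees with $T(z,\bar w)$ up to order $\mu$.
In local coordinates at $b_0$ write
$$
T(z,\overline{\pi b})\big(\bar v_I(b)\big)=
\sum_\gamma c_\gamma(z)(\overline{b-b_0})^\gamma,\qquad
c_\gamma\in\C[[z-x]].
$$
By hypothesis $\Phi(\pi b)(\bar v_I(b))$ vanishes identically near $b_0$.
Hence each $c_\gamma\circ\pi$ vanishes as a formal series at $b_0$, and by
the claim also at $a_0$. Thus $f$ vanishes to order $\mu$ at each point of
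$Y$. Taylor's formula, \eqref{loj}, and the compactness of $S$ give
$|f(a,b)|\lesssim\|\Phi\|_{C^{2\mu}}|\pi a-\pi b|^m$ on $S\times S$. This is
the desired estimate for $J^\mu\Phi$. Finally,
$J^\mu\Phi-J^m\Phi=O(|z-w|^{m+1})$.
\end{proof}

\begin{lma}\label{pull}
Assume that $F$ has continuous coefficients and that $F\equiv_k0$ in $U$.
Let $\sigma\in\Sigma$, and let $f$ be a Lipschitz map from an open subset of
a Euclidean space into $\bar\sigma\cap U$. Then almost everywhere
$$
|f^*F(\cdot,z)|\le C[F]_k|z-f|^k,\qquad z\in\bar\sigma\cap U,
$$
where $C$ only depends on the dimensions and the Lipschitz constant.
\end{lma}

\begin{proof}
Take a Whitney stratification of $\bar\sigma$ compatible with $\sigma$.
Almost every $p$ is a point of differentiability of $f$ and a density point
of $f^{-1}S$, where $S$ is the stratum through $f(p)$. At such a point the
image of $Df(p)$ lies in $T_{f(p)}S$. By Whitney's condition (a), this space
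is contained in a limit of spaces $T_{w_i}Z$ with $w_i\in\sigma$ and
$w_i\to f(p)$. The estimate follows by continuity.
\end{proof}

\section{Construction of Koppelman formulas near the diagonal}
\label{koppsec}

For $V\Subset\Omega$ and small $r>0$, let $\T_r(V)$ be the space of smooth
forms $A(w,z)$ in $dw,d\bar w$ that are defined for $w\in V$, $|z-w|<r$, and
are holomorphic in $z$. Let $D_w^\gamma$ denote real partial derivatives,
and put
$$
\|A\|_{r,N}=\sup\big\{|D^\gamma_wA(w,z)|:\
|\gamma|\le N,\ w\in V,\ z\in Z,\ |z-w|<r\big\}.
$$
Notice that only points $z$ in $Z$ enter.

\begin{prop}\label{kopp}
Let $V'\Subset V\Subset\Omega$ with $V$ pseudoconvex. For small $r$ there
are linear operators $\K_r\colon\T_r(V)\to\T_{r/4}(V')$, of degree $-1$, and
$\Pk_r$, from $\T_r(V)$ to the holomorphic functions of $z$ in a fixed
neighborhood of $\overline{V'}$, such that $\Pk_r$ vanishes in positive
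degrees and
\begin{equation}\label{koppr}
A=d\K_rA+\K_rdA+\Pk_rA,\qquad w\in V',\ z\in Z,\ |z-w|<r/4.
\end{equation}
For each $l$ there are $C$ and $N$, independent of $r$, such that
\begin{equation}\label{loss}
|D_w^\gamma\K_rA|+|\Pk_rA|\le Cr^{-N}\|A\|_{r,N},\qquad|\gamma|\le l,
\end{equation}
for all $w\in V'$ and all $z\in\C^n$ with $|z-w|<r/4$.
\end{prop}

\begin{proof}
We may assume that $Z$ has pure positive dimension and codimension. Indeed,
let $Z_e$ be the union of its $e$-dimensional components. Then
$\bigcup_eZ_e\times\C^{n-e}\times\{0\}\subset\Omega\times\C^n$ has pure
dimension $n$. We can regard $A$ as independent of the new variables, apply
the operators for this variety, and restrict the result to the subspace
where the new variables vanish.

Let $\delta$ be interior multiplication with
$2\pi i\sum(\zeta_j-z_j)\partial/\partial\zeta_j$, where $z$ is a parameter.
Recall from \cite{A} that a {\it weight} is a smooth form
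$g=g_{0,0}+\cdots+g_{n,n}$ in $\zeta$ with $(\delta-\dbar_\zeta)g=0$ and
$g_{0,0}(z)=1$. As $V$ is pseudoconvex, we can fix a weight $g$ that has
compact support in $V$, is holomorphic in $z$ near $\overline{V'}$, and
equals $1$ for $\zeta$ near $\overline{V'}$; see \cite[Example~2]{AS0}.

Let $R$ be the residue current of \cite{AW} associated to a Hermitian free
resolution of $\Ok_Z$ near $\overline V$, and let $H$ be Hefer morphisms.
The current $\mu=HR$ in $\zeta$ is holomorphic in $z$, and its components
have bidegrees $(k,k)$. We use two facts about it.

\smallskip
\noindent(R1) {\it If $z\in Z$, then $(\delta-\dbar_\zeta)\mu=0$, and
$f(z)=\int\mu\w g'f$ for each weight $g'$ with compact support and each $f$
that is holomorphic near this support.} See \cite{A} and
\cite[Section~3]{AS0}.

\smallskip
\noindent(R2) {\it There is a smooth modification $\pi\colon\tilde Z\to Z$
such that $R\w d\zeta_1\w\ldots\w d\zeta_n$ is the push-forward of a
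semi-meromorphic current on $\tilde Z$.} This is
\cite[Proposition~3.3]{AS2}.

\smallskip
We now allow the differentials $dw,d\bar w$ as well, and put
$\tilde d=\dbar_\zeta+d_w$ and $\nabla=\delta-\tilde d$. For a smooth form
$\Xi$ with compact support in $\zeta$, let $I(\Xi)=\int_\zeta\mu\w\Xi$. By
(R1) and Stokes' theorem,
\begin{equation}\label{stokes}
I(\nabla\Xi)=-dI(\Xi),\qquad z\in Z.
\end{equation}

Let $s=\sum(\bar\zeta_j-\bar w_j)d\zeta_j/2\pi i$. If $|z-w|<r/4$ and
$|\zeta-w|\ge r/2$, then $|\delta s|\ge|\zeta-w|^2/2$. There the form
$b=\sum_{k\ge1}s\w(\tilde ds)^{k-1}/(\delta s)^k$ is holomorphic in $z$ and
satisfies $\nabla b=1$. Let $\chi$ be a fixed smooth function of
$|\zeta-w|/r$ that is $1$ for $|\zeta-w|\le r/2$ and $0$ for
$|\zeta-w|\ge3r/4$. Put
$$
g_r=1-\nabla\big((1-\chi)b\big)=\chi-\tilde d\chi\w b,\qquad
b_r=(1-\chi)g\w b.
$$
Then $\nabla g_r=0$. For $w\in V'$ and small $r$ we have $g\w g_r=g_r$, and
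so $\nabla b_r=g-g_r$.

Let $\Lambda$ be the usual homotopy operator for the maps
$(w,\zeta)\mapsto(\zeta+\tau(w-\zeta),\zeta)$, $0\le\tau\le1$, followed by
deletion of all terms that contain some $d\zeta_j$. The ideal generated by
the $d\zeta_j$ is preserved by the homotopy, and modulo this ideal the
exterior derivative is $\tilde d$. As $A$ is holomorphic in $\zeta$, the
homotopy formula becomes
\begin{equation}\label{homot}
A(w,\zeta)-\Delta A(\zeta)=\tilde d\Lambda A+\Lambda dA,\qquad|\zeta-w|<r.
\end{equation}
We define
$$
\K_rA=I(g_r\w\Lambda A+b_r\w\Delta A),\qquad\Pk_rA=I(g\w\Delta A).
$$
For bidegree reasons $\Pk_rA=0$ if $A$ has positive degree.

Let $z\in Z$. The terms in $\mu\w g_r$ of bidegree $(n,n)$ in $\zeta$
contain no $dw$ or $d\bar w$, and for fixed $w$ the form $g_r$ is a weight.
Thus $A(w,z)=I(g_r\w A)$ by (R1). Since $\delta\Lambda A=0$, we get from
\eqref{stokes} that $I(g_r\w\tilde d\Lambda A)=dI(g_r\w\Lambda A)$.
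Similarly, \eqref{diag} gives
$\nabla(b_r\w\Delta A)=(g-g_r)\w\Delta A+b_r\w\Delta dA$, and hence
$$
I(g_r\w\Delta A)=\Pk_rA+dI(b_r\w\Delta A)+I(b_r\w\Delta dA).
$$
Together with \eqref{homot} this proves \eqref{koppr}.

The current in (R2) has finite order on compact sets. Therefore
$D_w^\gamma I(\Xi)$ is bounded by a fixed number of derivatives, in $w$ and
on $\tilde Z$, of the coefficients of $\Xi$ composed with $\pi$. The
derivatives of $g_r$ and $b_r$ are bounded by powers of $1/r$. Those of
$\Lambda A$ and $\Delta A$ are bounded by derivatives of the holomorphic
functions $a\mapsto D_w^{\gamma'}A(w',\pi a)$ at points where
$|\pi a-w'|\le3r/4$. Since $\pi$ is Lipschitz on compact sets, such a
function is bounded by $\|A\|_{r,|\gamma'|}$ on a ball of radius $\sim r$
around the point. Cauchy's estimates now give \eqref{loss}.
\end{proof}

\section{A Poincar\'e lemma in two variables}\label{poinsec}

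The following proposition is the core of the paper. Its conclusion is of the
same kind as its hypothesis, so it can be applied repeatedly.

\begin{prop}\label{poin}
Let $U'\Subset U\Subset\Omega$ with $U$ pseudoconvex, and let $\Sigma$ cover
$U$. There is $\alpha\in(0,1)$, and for each $\ell\ge1$ an integer
$k\ge\ell$, with the following property. If $F\in\T^q(U)$ and $dF\equiv_k0$
in $U$, then
$$
F\equiv_\ell dG+P\quad\text{in }U',
$$
where $G\in\T^{q-1}(U')$ and $P=P(z)\in\Ok(U')$. Here $G=0$ if $q=0$, and
$P=0$ if $q>0$. Both depend linearly on $F$. For $F$ of bounded degree in
$z$, also $G$ has bounded degree in $z$, and
$$
\|G\|_{C^{1,\alpha}(U')}+\sup_{U'}|P|+[F-dG-P]_\ell\lesssim
\|F\|_{C^1(U)}+[dF]_k.
$$
\end{prop}

\begin{proof}
Choose pseudoconvex sets $U'\Subset U_3\Subset U_2\Subset U_1\Subset U$. Let
$\Theta=dF$. All constructions below are linear in $F$, and in the estimates
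we assume that $\|F\|_{C^1}+[\Theta]_k\le1$. The letter $N$ denotes
exponents that may depend on $\ell$ but not on $k$.

\smallskip
\noindent{\it Step 1: Deformation and regularization.}
Apply Proposition~\ref{deform} to $\overline U$ and the functions
$\dist(\cdot,\sigma)$, $\sigma\in\Sigma$. After increasing $M$ by one and
decreasing $t_0$, we have
\begin{equation}\label{into}
h_t(y)\in\bar\sigma\quad\text{if}\quad\dist(y,\sigma)\le3(2t)^M,
\end{equation}
and $|h_t(y)-y|\lesssim t$. For $u$ in the unit ball of $\C^n$, let
$f_u(t,w)=h_t(w+t^Mu)$. If $t_0$ is small, this is a Lipschitz map
$[0,t_0]\times U_1\to U$ with $f_u(0,w)=w$. Let $\rho$ be a smooth
probability density with compact support in the unit ball. Put
$t_j=2^{-j}t_0$, $r_j=t_j^M$, and
$$
A_jF=\int f_u(t_j,\cdot)^*F\,\rho(u)\,du,\qquad
B_jF=-\int\!\!\int_{t_{j+1}}^{t_j}
\Big(\frac{\partial}{\partial t}\lrcorner f_u^*F\Big)dt\,\rho(u)\,du.
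$$
Define $A_j\Theta$ and $B_j\Theta$ in the same way. The homotopy formula
holds for Lipschitz homotopies in the sense of currents, as one sees by
smoothing the homotopy. Hence
\begin{gather}
dA_jF=A_j\Theta,\qquad A_{j+1}F-A_jF=dB_jF+B_j\Theta,\label{ab}\\
F=A_0F+d\sum_{j\ge0}B_jF+\sum_{j\ge0}B_j\Theta.\label{total}
\end{gather}

The forms $h^*F$ and $h^*\Theta$ are bounded. For fixed $t$, the averages
over $u$ are combinations, with bounded coefficients, of convolutions of
their components with the kernels $\rho$, $u_i\rho$ and $\bar u_i\rho$ at
scale $t^M$. Thus the forms just defined are smooth, and
\begin{equation}\label{bounded}
|D_w^\gamma B_jF|+|D_w^\gamma B_j\Theta|\lesssim t_jr_j^{-|\gamma|}.
\end{equation}
Let $\alpha=1/(2M)$. On compact subsets of $U_1$, the $C^\alpha$-norms of
$B_jF$ and $B_j\Theta$ are then $\lesssim t_jr_j^{-\alpha}=t_j^{1/2}$. So
both series in \eqref{total} converge in $C^\alpha$.

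By \eqref{into}, $h$ maps the set where $t_{j+1}\le t\le t_j$ and
$\dist(y,\sigma)<3r_j$ into $\bar\sigma$. Lemma~\ref{pull}, applied to $h$
and to $h_{t_j}$, therefore gives
\begin{equation}\label{small}
|D_w^\gamma A_j\Theta|+t_j^{-1}|D_w^\gamma B_j\Theta|\lesssim
r_j^{-|\gamma|}\big(|z-w|+t_j\big)^k
\end{equation}
if $z\in\bar\sigma\cap U$, $w\in U_1$, and $\dist(w,\sigma)\le r_j$. Since
$\Sigma$ covers $U$, it follows that for each $N$
\begin{equation}\label{small2}
\|A_j\Theta\|_{r_j,N}+\|B_j\Theta\|_{r_j,N}\lesssim t_j^kr_j^{-N}.
\end{equation}

\smallskip
\noindent{\it Step 2: Removal of the errors.}
Apply Proposition~\ref{kopp} to $U_2\Subset U_1$ and let
$Y_j=\K_{r_j}A_j\Theta$. The form $A_j\Theta$ is closed and has positive
degree, so $dY_j=A_j\Theta$ for $z\in Z$. Define
$E_j\in\T_{r_{j+1}/4}(U_2)$ by
$$
E_{-1}=A_0F-Y_0,\qquad E_j=B_j\Theta+Y_j-Y_{j+1},\quad j\ge0.
$$
By \eqref{ab}, $dE_j=0$ for $z\in Z$. We now apply Proposition~\ref{kopp} to
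$U_3\Subset U_2$ with $r=r_{j+1}/4$, and put $S_j=\K_rE_j$ and
$P_j=\Pk_rE_j$. By \eqref{loss}, $\K_rdE_j=0$. Thus
\begin{equation}\label{solved}
E_j=dS_j+P_j,\qquad w\in U_3,\ z\in Z,\ |z-w|<r_{j+1}/16.
\end{equation}
From \eqref{small2} and two applications of \eqref{loss} we get
\begin{equation}\label{tiny}
|Y_j|,\ |P_j|,\ |D_w^\gamma S_j|\ \lesssim\ t_j^kr_j^{-N},
\qquad|\gamma|\le2.
\end{equation}
These bounds hold wherever the forms are defined, not only for $z\in Z$.

Let $T_j(w,\cdot)$ be the Taylor polynomial of degree $\ell$ of
$S_j(w,\cdot)$ at $z=w$. By Cauchy's estimates, with a larger $N$,
\begin{equation}\label{taylor}
\|T_j\|_{C^2(U_3)}\lesssim t_j^kr_j^{-N}.
\end{equation}
The form $dS_j-dT_j$ is holomorphic in $z$ and vanishes to order $\ell$ at
$z=w$. After increasing $N$ once more, the Schwarz lemma gives
\begin{equation}\label{taylor2}
|dS_j-dT_j|\lesssim t_j^kr_j^{-N}|z-w|^\ell,\qquad|z-w|<r_{j+1}/16.
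\end{equation}
We now fix $k=M(N+\ell)$, so that $t_j^kr_j^{-N}=r_j^\ell$, and put
$$
G_0=\sum_{j\ge0}B_jF+\sum_{j\ge-1}T_j,\qquad P=\sum_{j\ge-1}P_j.
$$
Then $P$ is bounded and holomorphic in $U_3$, and $G_0$ is a polynomial in
$z$. By \eqref{total}, \eqref{bounded} and \eqref{taylor}, both $G_0$ and
$dG_0$ are of class $C^\alpha$ on compact subsets of $U_3$.

\smallskip
\noindent{\it Step 3: Conclusion.}
Let $z,w\in\sigma\cap U'$. We claim that $|F-dG_0-P|\lesssim|z-w|^\ell$. The
left hand side is bounded, so we may assume that $|z-w|<r_0/16$. Take any
$J\ge0$ with $|z-w|<r_J/16$. Since
$$
\sum_{-1\le j<J}E_j=A_0F+\sum_{0\le j<J}B_j\Theta-Y_J,
$$
it follows from \eqref{total} and \eqref{solved} that
$$
F-dG_0-P=\sum_{-1\le j<J}(dS_j-dT_j)+Y_J+
\sum_{j\ge J}(B_j\Theta-dT_j-P_j).
$$
The first sum is $O(|z-w|^\ell)$ by \eqref{taylor2}. By \eqref{small},
$\sum_{j\ge J}|B_j\Theta|\lesssim t_J^k\le r_J^\ell$. The other terms add up
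to $O(r_J^\ell)$ by \eqref{tiny} and \eqref{taylor}. If $z\ne w$ we take $J$
maximal, so that $r_J\sim|z-w|$. If $z=w$ we let $J\to\infty$. This proves
the claim.

Finally, let $\chi$ be a cutoff function in $U_3$ that is $1$ near
$\overline{U'}$. Let $\Gamma$ be convolution with the fundamental solution
of $dd^*+d^*d$ in $\C^n_w$, and put $G=d^*\Gamma d(\chi G_0)$. Then
$dG=d(\chi G_0)=dG_0$ in $U'$. As $d(\chi G_0)$ is of class $C^\alpha$, the
Schauder estimates show that $G$ is of class $C^{1,\alpha}$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{global}}\label{pfs}

Smoothness on the regular part is arranged by a regularization in the manner
of de~Rham. Call a linear operator $\A$ of degree $-1$ on the
$(0,*)$-currents of a complex manifold a {\it parametrix} if it maps smooth
forms to smooth forms and $\Rk=1-\dbar\A-\A\dbar$ is smoothing.

\begin{lma}\label{reg}
(i) Let $0<\alpha<1$. There is a parametrix $\A$ on $Z_{reg}\cap\omega$ such
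that if $\psi$ is the pull-back of $\Psi\in C^{1,\alpha}(\omega)$, then
$\A\psi$ is the pull-back of a form whose $C^{2,\alpha/2}(\C^n)$-norm is at
most $\|\Psi\|_{C^{1,\alpha}(\omega)}$.

\smallskip
\noindent(ii) Assume that near each point of $X$ the form $\psi$ is of class
$C^{1,\alpha}$ for some $\alpha>0$. There is a parametrix $\A$ on $X_{reg}$
such that near each point of $X$ the form $\A\psi$ is of class
$C^{2,\alpha}$ for some $\alpha>0$.
\end{lma}

\begin{proof}
Choose a Hermitian metric on the manifold, and let $Q$ be a properly
supported pseudodifferential inverse of $\dbar\dbar^*+\dbar^*\dbar$ modulo
smoothing operators. Then $\A_0=\dbar^*Q$ is a parametrix of order $-1$.
Hence $\A_0\psi$ is locally $C^{2,\alpha}$ on any open set where $\psi$ is
$C^{1,\alpha}$. Let $\chi_1,\chi_2,\ldots$ be a locally finite partition of
unity with compact supports in coordinate charts, let $S_i$ be a mollifier
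of very small radius $\epsilon_i$ in the $i$th chart, and put
$$
\A=\sum_i(1-S_i)\chi_i\A_0.
$$
Since $\A-\A_0$ is smoothing, $\A$ is a parametrix. The norm of
$1-S_i\colon C^{2,\alpha}\to C^{2,\alpha/2}$ is $O(\epsilon_i^{\alpha/2})$.

In (i) we use restrictions of ambient charts in which $Z$ is a coordinate
plane. The $i$th term of $\A\psi$ is extended by means of the coordinate
projection and a fixed cutoff function. If $\epsilon_i$ is small, the
extension has norm at most $2^{-i}\|\Psi\|_{C^{1,\alpha}(\omega)}$, and we
can sum over $i$.

In (ii), take a locally finite family of embedded open sets $X_\nu$ on which
$\psi$ is $C^{1,\alpha_\nu}$, $0<\alpha_\nu<1$. Take cutoff functions
$\theta_\nu$ in $X_\nu$ such that each point has a neighborhood where some
$\theta_\nu=1$. The support of the $i$th term meets only finitely many
$X_\nu$. We can thus choose $\epsilon_i$ so that, for each $\nu$,
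$\theta_\nu$ times this term has an ambient extension with
$C^{2,\alpha_\nu/2}$-norm at most $2^{-i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose pseudoconvex sets
$\omega\Subset U_{-1}\Subset U_0\Subset\cdots\Subset U_n\Subset\Omega$ and a
family $\Sigma$ that covers $U_n$. Let $k_{-1}=2$, and let $k_q$ be the
integer given by Proposition~\ref{poin} for $U_{q-1}\Subset U_q$ and
$\ell=k_{q-1}$. Put $m=k_n$.

We first need a linear choice of extensions. Let $W\Subset\Omega$ be a
neighborhood of $\overline{U_n}$ and of the closures of the pieces. Let
$\Nk$ be the space of $(0,*)$-test forms in $\C^n$ that pull back to zero on
$Z_{reg}\cap W$. Given $\phi\in\E_{0,q}(Z)$, take a smooth extension and
multiply it by a fixed cutoff function in $\Omega$ that is $1$ on $W$. Call
the result $\Phi$. Let $E\phi$ be the orthogonal projection of $\Phi$ onto
$\Nk^\perp$ in the Sobolev space $H^s(\C^n)$, with $s$ large. It only
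depends on $\phi$. The form $E\phi-\Phi$ is in the $H^s$-closure of $\Nk$,
and so $\dbar E\phi-E\dbar\phi$ is in its $H^{s-1}$-closure. By Sobolev's
inequality, Lemma~\ref{polar} extends to these closures. In view of
\eqref{jet}, the form $J\phi=J^mE\phi$ thus satisfies
\begin{equation}\label{lift}
J\phi\equiv_mJ^m\Phi,\qquad dJ\phi\equiv_mJ\dbar\phi\qquad\text{in }U_n.
\end{equation}

By descending induction we construct linear maps
$G_q\colon\E_{0,q}(Z)\to\T^{q-1}(U_{q-1})$ such that
\begin{equation}\label{chain}
J\phi\equiv_{k_{q-1}}dG_q\phi+G_{q+1}\dbar\phi+\Pk\phi
\qquad\text{in }U_{q-1},
\end{equation}
where $\Pk\phi$ is holomorphic, and zero unless $q=0$. Let $G_{n+1}=0$. If
$G_{q+1}$ is constructed, put $F=J\phi-G_{q+1}\dbar\phi$. Then
$dF\equiv_{k_q}0$ in $U_q$, by \eqref{lift} and by \eqref{chain} for
$\dbar\phi$. Proposition~\ref{poin} now provides $G_q\phi$ and $\Pk\phi$. At
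each stage the norms in that proposition are bounded by a fixed $C^N$-norm
of $\Phi$.

Let $\K^0\phi$ be the pull-back of $\Delta G_q\phi$. By \eqref{diag},
\eqref{lift} and \eqref{chain}, the operators $\K^0$ and $\Pk$ satisfy
\eqref{kop1}, \eqref{kop2} and \eqref{est} for some $\alpha$. With $\A$ from
Lemma~\ref{reg}~(i), put
$$
\K=\K^0-\dbar\A\K^0+\A\K^0\dbar.
$$
Then $\dbar\K+\K\dbar=\dbar\K^0+\K^0\dbar$, and \eqref{est} holds for $\K$
with $\alpha/2$. If $\phi$ has positive degree, then
$$
\K\phi=\Rk\K^0\phi+\A(\dbar\K^0\phi+\K^0\dbar\phi)=\Rk\K^0\phi+\A\phi,
$$
and this form is smooth on $Z_{reg}\cap\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Take a locally finite cover of $X$ by relatively compact open sets $X_i$,
each embedded as a subvariety of a ball $\Omega_i$. Choose balls
$U_i^{q+1}\Subset\cdots\Subset U_i^0\Subset\Omega_i$ such that the sets
$X_i\cap U_i^{q+1}$ still cover $X$. Let $\Sigma_i$ be a family of pieces of
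$X_i$ that covers $U_i^0$.

For $I=(i_0<\cdots<i_\nu)$, the intersection $X_I$ of the $X_i$, $i\in I$,
is embedded as a subvariety of $\Omega_I=\prod_{i\in I}\Omega_i$. We only
consider $I$ with $X_I\ne\emptyset$. Let $U_I^j=\prod_{i\in I}U_i^j$. The
intersections $\bigcap_{i\in I}\sigma_i$, $\sigma_i\in\Sigma_i$, are pieces
of $X_I$, and they cover $U_I^0$. If $I\subset I'$, we pull back forms in
two variables by applying the projection $\Omega_{I'}\to\Omega_I$ to both
$w$ and $z$. This commutes with $d$, $\Delta$ and $J^m$, and it preserves
the relations $\equiv_k$. We thus have a \v Cech coboundary operator
$\check\delta$ on cochains of such forms.

Choose integers $k_I\ge\ell_I\ge2$ by descending induction on
$\nu=q,\ldots,0$ as follows. If $\nu=q$, let $\ell_I=2$. If $\nu<q$, take
$\ell_I\ge k_{I'}$ for the finitely many $I'\supset I$ with one more index.
Let $k_I$ be given by Proposition~\ref{poin} for
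$U_I^{\nu+1}\Subset U_I^\nu$ and $\ell=\ell_I$.

Let $\Phi_i$ be a smooth extension of $\phi$ to $\Omega_i$, and let
$F_i=J^{k_i}\Phi_i$. By \eqref{jet} and Lemma~\ref{polar},
$dF_i\equiv_{k_i}0$ and $F_i\equiv_{k_{ij}}F_j$. Proposition~\ref{poin}
gives $G_i$ with $F_i\equiv_{\ell_i}dG_i$ in $U_i^1$. Suppose that the $G$
with $\nu$ indices have been defined, where $1\le\nu\le q$. For $I$ with
$\nu+1$ indices put $F_I=(\check\delta G)_I\in\T^{q-\nu}(U_I^\nu)$. Then
$$
dF_I\equiv_{k_I}(\check\delta F)_I\equiv_{k_I}0.
$$
The last relation was just noted for $\nu=1$, and for $\nu>1$ it holds since
$\check\delta^2=0$. Hence, in $U_I^{\nu+1}$, we have
$F_I\equiv_{\ell_I}dG_I$ if $\nu<q$, and $F_I\equiv_2P_I$ with $P_I$
holomorphic if $\nu=q$.

Apply $\Delta$ to the $G_I$ and pull back to $X_{reg}$. On the Stein cover
$\{X_i\cap U_i^{q+1}\}$ we get $\nu$-cochains $\psi^\nu$ of
$(0,q-1-\nu)$-forms with
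$$
\dbar\psi^0=\phi,\qquad
\dbar\psi^\nu=\check\delta\psi^{\nu-1}\quad(0<\nu<q),\qquad
\check\delta\psi^{q-1}=P.
$$
Here $P=(P_I)$ is a cocycle with values in $\Ok_X$. By hypothesis and
Leray's theorem it is a coboundary. After subtracting a holomorphic cochain
from $\psi^{q-1}$ we may assume that $P=0$.

The $\psi^\nu$ take values in the sheaf of forms $\psi$ such that both
$\psi$ and $\dbar\psi$ are locally of class $C^{1,\alpha}$ on $X$ for some
$\alpha>0$. This sheaf is stable under $\dbar$ and admits partitions of
unity. If $q>1$ we can therefore write $\psi^{q-1}=\check\delta u$ within
this sheaf, and replace $\psi^{q-2}$ by the cocycle $\psi^{q-2}-\dbar u$.
Continuing in this way we arrive at a global section $\psi$ with
$\dbar\psi=\phi$. With $\A$ from Lemma~\ref{reg}~(ii), the solution
$\psi-\dbar\A\psi=\Rk\psi+\A\phi$ has all the stated properties.
\end{proof}

\begin{remark}
On an arbitrary $X$ the proof gives a solution as soon as the class of $P$
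in $H^q(X,\Ok_X)$ vanishes. We have not compared this class with the one in
\cite[Theorem~1.3]{AS0}.
\end{remark}

\section{Examples}\label{exsec}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Take $m\ge3$ with $m\alpha>1$. In coordinates $(x,y)\in\C^d\times\C$, let
$p_0=x_1^m$ and $p_j=x_jx_1^m$ for $1\le j\le q$. Put
$$
Z=\Big\{y\prod_{j=0}^q(y-p_j)(y-ip_j)=0\Big\},\qquad\phi=\bar y\,d\bar x,
$$
where $d\bar x=d\bar x_1\w\ldots\w d\bar x_q$. Thus $Z$ is a union of graphs
$y=p(x_1,\ldots,x_q)$. On such a graph $\phi=\bar p\,d\bar x$, which is
$\dbar$-closed.

Suppose that $\Psi$ is a $(0,q-1)$-form of class $C^{1,\alpha}$ near
$0\in\C^{d+1}$ with $\dbar\Psi=\phi$ on $Z_{reg}$. By continuity this
equation holds everywhere near $0$ on each graph. After restricting to
$x_{q+1}=\cdots=x_d=0$ we may assume that $d=q$. Write
$\Psi=\Psi'+d\bar y\w\Psi''$, where $\Psi'$ and $\Psi''$ contain no
$d\bar y$, and let $\psi_p$ be the pull-back of $\Psi$ to the graph of $p$.
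By Taylor's formula in $y$,
$$
\psi_p-\psi_0=pa+\bar pb+d\bar p\w e+O\big(|p|^{1+\alpha}+|p||dp|\big).
$$
Here $a$, $b$ and $e$ are the values at $y=0$ of $\partial\Psi'/\partial y$,
$\partial\Psi'/\partial\bar y$ and $\Psi''$. They do not depend on $p$. For
$p=p_j$, $0\le j\le q$, it follows that
$$
\tfrac12\big(\psi_p-\psi_0+i(\psi_{ip}-\psi_0)\big)-\dbar(\bar pe)=
\bar p(b-\dbar e)+\rho_j,
$$
where the $\rho_j$ are continuous. By the choice of $m$,
\begin{equation}\label{rest}
\rho_0=o(|x|^{m+1}),\qquad\rho_j=o(|x|^{m+2}),\quad j\ge1.
\end{equation}
Let $\beta=\bar p_0(b-\dbar e)$. Applying $\dbar$ in the sense of currents
we get
$$
\dbar(\beta+\rho_0)=\bar x_1^m\,d\bar x,\qquad
\dbar(\bar x_j\beta+\rho_j)=\bar x_j\bar x_1^m\,d\bar x,\quad j\ge1.
$$
Hence $d\bar x_j\w\beta=\bar x_j\dbar\rho_0-\dbar\rho_j$. Since
$\dbar\beta=\sum_j(\partial/\partial\bar x_j)(d\bar x_j\w\beta)$, we
conclude that
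$$
\bar x_1^m\,d\bar x=\dbar\rho_0+\sum_{j=1}^q
\frac{\partial}{\partial\bar x_j}\big(\bar x_j\dbar\rho_0-\dbar\rho_j\big).
$$
Let both sides act on $r^{-2q}\chi(x/r)\,dx_1\w\ldots\w dx_q$, where $\chi$
is a test function with $\int\bar x_1^m\chi\neq0$. The left hand side gives
$cr^m$ with $c\neq0$. By \eqref{rest}, the right hand side gives $o(r^m)$ as
$r\to0$. This is a contradiction.
\end{proof}

\section{Forms of bidegree $(p,q)$}\label{pqsec}

\begin{proof}[Proof of Theorem~\ref{pq}]
Let $\hat Z$ be the closure in $\Omega\times\Lambda^p\C^n$ of the vector
bundle $\Lambda^pT_{1,0}Z_{reg}$. It is a subvariety. In fact, let
$\mathcal J$ be the ideal sheaf of $Z$, and consider the analytic set of all
$(z,v)$ such that $z\in Z$ and $v$ is annihilated at $z$ by the $p$-forms
$df\w\gamma$, $f\in\mathcal J$. Then $\hat Z$ is the union of those of its
components that do not lie over $Z_{sing}$.

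To an ambient $(p,q)$-form $\Phi=\sum_L\Phi_L\w dz_L$ we associate the
$(0,q)$-form $\hat\Phi=\sum_Lv_L\Phi_L$. This map commutes with $\dbar$.
Moreover, $\Phi$ pulls back to zero on $Z_{reg}$ if and only if $\hat\Phi$
does so on $\hat Z_{reg}$. In the other direction, for a $q$-form $F$ in two
variables on $\Omega\times\Lambda^p\C^n$, put
$$
\Delta_pF=\sum_L\Delta F_L\w dz_L,\qquad
F_L(w,z)=\frac{\partial}{\partial v_L}F\big((w,0),(z,v)\big)\Big|_{v=0}.
$$
Then $\dbar\Delta_p=\Delta_pd$, and $\Delta_pJ^m\hat\Phi=\Phi$ for $m\ge1$.
Since $F$ is a polynomial in $(z,v)$, no regularity is lost. For a
holomorphic function $P(z,v)$ the same formula gives a holomorphic $p$-form.

If $F\equiv_20$ for a family of pieces of $\hat Z$ that covers a
neighborhood of $(z,0)$, where $z\in Z_{reg}$, then the pull-back of
$\Delta_pF$ vanishes at $z$. To see this, let $v\in\Lambda^pT_zZ$. The
closure of some piece contains $(z,\epsilon_iv)$ for a sequence
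$\epsilon_i\searrow0$, and hence also $(z,0)$. As $\hat Z$ is smooth at
$(z,0)$, the restriction of $F((z,0),(z,\epsilon_iv))$ to $T_zZ$ is
$O(\epsilon_i^2)$. So its derivative in the direction $v$ vanishes, as
required.

We can now carry out the construction in the proof of Theorem~\ref{main} for
$\hat\phi$ on $\hat Z$, with $\omega$ replaced by its product with a ball
around $0$, and apply $\Delta_p$ instead of $\Delta$ to \eqref{chain}.

For Theorem~\ref{global}, notice that the $\hat X_i$ glue to an analytic
space, since changes of local embeddings extend holomorphically to the
ambient spaces. Construct the $G_I$ and $P_I$ on this space, with the
$U_i^j$ replaced by their products with nested balls around $0$ in the
fibers. Then apply $\Delta_p$, which on a product of ambient spaces is the
sum of the above expressions over the factors. We get cochains of
$(p,*)$-forms on $X$ and a cocycle with values in $\widehat\Omega^p_X$. In
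both cases the rest of the proof is unchanged, because Lemma~\ref{reg} holds
for $(p,*)$-forms with the same proof.
\end{proof}

\def\listing#1#2#3{{\sc #1}:\ {\it #2},\ #3.}

\end{document}
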